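\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Cal}{Cal}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\BB}{\mathbb B}
\newcommand{\Hel}{\mathcal H}
\newcommand{\id}{\mathrm{id}}
\numberwithin{equation}{section}

\title{Helicity is all that a vanishing Lie bracket conserves\\ for three-dimensional rough vector fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
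\maketitle

\begin{abstract}
Let $\alpha<1$ and $1/p+1/q>1$, with $p,q$ finite. We prove that two smooth, exact, nowhere vanishing vector fields on a closed three-manifold are joined by a divergence-free solution of $\partial_tB+[u,B]=0$, with $u\in C^\alpha\cap W^{1,p}$ and $B\in C^\alpha\cap W^{1,q}$, if and only if they have the same helicity. Thus a velocity field with a unique Regular Lagrangian Flow can reconnect magnetic lines in every way that helicity allows. The statement is false for $p=q=2$ and for $\alpha=1$. We also prove that a continuous field cannot change its braiding as long as it remains braided.
\end{abstract}

\noindent Keywords: Lie bracket, rough vector fields, Regular Lagrangian Flows, helicity, magnetic reconnection.

\medskip
\noindent MSC2020: 35Q49, 35D30, 37C10, 76W05.

\section{Introduction}

This paper studies what a vanishing Lie bracket still implies when it no longer forces two flows to commute. For smooth bounded vector fields, with $[X,Y]=DY\,X-DX\,Y$, one has
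\begin{equation}\label{eq:classical}
[X,Y]=0\quad\iff\quad \phi^X_t\circ\phi^Y_s=\phi^Y_s\circ\phi^X_t\quad\text{for all }t,s.
\end{equation}
This equivalence was extended to Lipschitz fields in \cite{RS}. For Sobolev fields with bounded divergence, the flows are the Regular Lagrangian Flows of \cite{DL,Amb}. In that setting \eqref{eq:classical} was proved when one field is Lipschitz \cite{RST,CT}, under a differentiability assumption on one flow \cite{CT}, and, by Rebucci and Zizza \cite{RZ}, for continuous fields in the plane. Recently Bianchini and Talamini \cite{BT} proved it for bounded $W^{1,2}$ fields in every dimension. They also showed that a discontinuous planar example, going back to Nelson, violates it in $W^{1,p}$ for $p<2$. So the question raised in \cite{RZ}, that of the geometric meaning of $[X,Y]=0$, remains to be answered below the threshold.

We answer it in the setting of magnetohydrodynamics, one of the motivations of \cite{RZ} (see also \cite{Bre}). Let $M$ be a closed, connected, oriented Riemannian three-manifold with volume form $\mu$. Let $u$ and $B$ be time-dependent divergence-free fields on $M$. The fields $X=\partial_t+u$ and $Y=B$ on $\R\times M$ have vanishing bracket exactly when the ideal induction equation
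\begin{equation}\label{eq:ind}
\partial_tB+[u,B]=0
\end{equation}
holds. Here \eqref{eq:classical} is Alfv\'en's theorem: the lines of $B$ are frozen into the flow of $u$, so all the dynamical invariants of $B$ are conserved. One of them is distinguished. A field is \emph{exact} if $i_B\mu=dA$ for a one-form $A$, and its \emph{helicity} is then $\Hel(B)=\int_MA\wedge dA$, see \cite{AK}. Taylor's relaxation theory \cite{Tay} rests on the hypothesis that in a turbulent plasma helicity survives and the other invariants do not.

Throughout the paper we fix
\begin{equation}\label{eq:exp}
0<\alpha<1,\qquad 1\le p,q<\infty,\qquad \frac1p+\frac1q>1 .
\end{equation}

\begin{definition}\label{def:ev}
An \emph{ideal evolution} from $B_0$ to $B_1$ is a pair of divergence-free fields $(u,B)$ such that:
\begin{enumerate}
\item \eqref{eq:ind} holds in the sense of distributions on $\R\times M$, with $(u,B)=(0,B_0)$ for $t\le0$ and $(u,B)=(0,B_1)$ for $t\ge1$;
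\item $u\in C^\alpha\cap W^{1,p}$ and $B\in C^\alpha\cap W^{1,q}$ in space and time, on $(-1,2)\times M$;
\item $u$ and $B$ are smooth outside a countable closed set of times, and $|\partial_tu|+|u||\nabla u|+|B||\nabla B|$ is bounded.
\end{enumerate}
\end{definition}

We call a zero of $B$ \emph{linear} if, in some volume-preserving chart centred at it, $B(x)=Lx$ with $L$ an invertible matrix. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $B_0,B_1$ be smooth exact vector fields on $M$ which have no zeros or, more generally, only linear zeros. Then
\[
\text{there is an ideal evolution from $B_0$ to $B_1$}\quad\iff\quad\Hel(B_0)=\Hel(B_1).
\]
\end{theorem}

No other relation between $B_0$ and $B_1$ is required, not even a homotopy through nowhere vanishing fields. For instance, on the flat torus or the round sphere, every nowhere vanishing exact field with nonzero helicity can be driven to a field of least energy with that helicity, since such minimizers can be chosen without zeros. If the helicity is zero, the field can be driven to an arbitrarily small multiple of itself. The exponent $p$ may be as large as we wish. The theorem also shows that the planar result of \cite{RZ} fails in dimension four, even for H\"older exponents close to one. It is false for $p=q=2$ and for $\alpha=1$ (Remark \ref{rem:sharp}).

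The half of Taylor's hypothesis which asserts that helicity survives was proved in \cite{FL}. Theorem \ref{thm:main} is a kinematic form of the other half. By the last condition in Definition \ref{def:ev}, $(u,B)$ solves the full ideal MHD system with a bounded body force; we make no claim about the unforced system. Convex integration gives unforced solutions of much lower regularity \cite{FLS,GS}, and a non-uniqueness result for the transport of currents is in \cite{DFLM}. In the smooth category, helicity is the only invariant with a sufficiently regular derivative \cite{EPT,KPY}, but there are other $C^1$-continuous invariants \cite{CCT}.

\subsubsection*{The exchange of two slabs}
The first part of the proof constructs one kind of reconnection. Let $\T=\R/\Z$. We write $B\sim B'$ \emph{in} $\Omega$ if there is an ideal evolution from $B$ to $B'$ whose velocity vanishes, and whose magnetic field is constant in time, outside a compact subset of the open set $\Omega$.

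\begin{proposition}\label{prop:swap}
Let $B$ be a smooth divergence-free field on $\Omega=(-2,2)^2\times\T$, with coordinates $(x,y,z)$. Assume that $B=\partial_y$ near $\{|x|\ge\frac12\}\cup\{y=-1,0,1\}$. Let $B'$ be obtained from $B$ by exchanging the slabs $\{-1<y<0\}$ and $\{0<y<1\}$ by translation. Then $B\sim B'$ in $\Omega$.
\end{proposition}

The heuristics are as follows. After a smooth deformation, $B$ and $B'$ differ only in a solid torus, where both are Hamiltonian fields on the meridian discs. In each disc we squeeze the region where they differ to a point. By itself this makes the field unbounded, because a fixed flux has to pass through a small region. We therefore fold the core of the torus, at the same time, towards a curve of dimension close to three. This spreads the flux along a very long curve, and both fields converge in $C^\alpha$ to the same limit. The limit curve plays the role of Whitney's arc of critical points \cite{Whi}. The use of a self-similar cascade in finite time follows \cite{Dep,ACM}.

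\subsubsection*{The general case}
Proposition \ref{prop:swap} lets us insert commutators into the holonomy of a flow box. Banyaga's theorem \cite{Ban} then leaves only the Calabi invariant, which is the helicity. The link between these two invariants is due to Gambaudo and Ghys \cite{GG}, and it was combined with Banyaga's theorem in \cite{ES}. This argument, together with a treatment of transit times, proves the theorem within a homotopy class of nowhere vanishing fields. A second cascade, concentrated at a point, changes the homotopy class and creates or removes zeros.

\subsubsection*{Braided fields}
Our solutions vanish somewhere at their singular times, and some degeneration of this kind is unavoidable. Let $U\subset\R^2$ be an open rectangle, $Q=U\times(-1,1)$, and let $y$ be the last coordinate. The \emph{holonomy} of a field whose lines cross $Q$ from bottom to top is the map of $U$ that sends the entry point of a line to its exit point.

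\begin{proposition}\label{prop:rigid}
Let $u$ be bounded and let $B$ be continuous and divergence-free on $\R\times\R^3$, with $\partial_tB=\curl(u\times B)$ in the sense of distributions. Assume that $(u,B)=(0,\partial_y)$ outside a fixed compact subset of $Q$, and that $(u,B)=(0,B_0)$ for $t\le0$ and $(u,B)=(0,B_1)$ for $t\ge1$, with $B_0,B_1$ smooth. If $B\cdot\partial_y>0$ everywhere, then $B_0$ and $B_1$ have the same holonomy.
\end{proposition}

No derivative of $u$ or $B$ is assumed here. The proof uses Hofer's displacement energy, in the spirit of the work of Cardin and Viterbo on commuting Hamiltonians \cite{CV}. Constraints beyond helicity for braided fields were observed numerically in \cite{YHW}.

\subsubsection*{Outline of the paper}
Section \ref{S:pre} collects the known results that we use, and proves the necessity part of Theorem \ref{thm:main}. Proposition \ref{prop:swap} is proved in Section \ref{S:tube}. Section \ref{S:nv} treats homotopic nowhere vanishing fields, and Section \ref{S:zeros} completes the proof of Theorem \ref{thm:main}. Section \ref{S:rem} contains the proof of Proposition \ref{prop:rigid} and discusses the hypotheses.

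\section{Preliminaries}\label{S:pre}

\subsection{Helicity and ideal evolutions}
For a one-form $a$, the field $\curl a$ is defined by $i_{\curl a}\mu=da$. In the plane, $\nabla^\perp=(-\partial_2,\partial_1)$. If $B$ is exact and $B'=B+\curl a$ with $a$ compactly supported, the \emph{relative helicity} is
\begin{equation}\label{eq:rel}
\Hel(B',B)=\int a\wedge(2\,i_B\mu+da).
\end{equation}
On $M$ it equals $\Hel(B')-\Hel(B)$. We also use it for fields on a ball that agree near the boundary. It is additive, and it does not change if $i_{B'}\mu$ is pulled back by a compactly supported isotopy.

A point where $B\ne0$ lies in a flow box, that is, a chart $(\xi,y)\in\R^2\times\R$ in which $\mu=d\xi\,dy$ and $B=\partial_y$. For $H$ compactly supported in the box, $\partial_y+\nabla_\xi^\perp H=B-\curl(H\,dy)$, and \eqref{eq:rel} gives
\begin{equation}\label{eq:twist}
\Hel(\partial_y+\nabla^\perp_\xi H,\partial_y)=-2\int H\,d\xi\,dy .
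\end{equation}
We call this modification a \emph{twist}. A twist can give the helicity any value. It creates no zeros, and neither does the segment joining it to $B$.

By concatenation and time reversal, $\sim$ is an equivalence relation. It is preserved by smooth changes of coordinates with constant Jacobian, and by multiplication of both fields by a constant. If $\psi$ is the endpoint of a smooth, compactly supported, volume-preserving isotopy, then $B\sim\psi_*B$.

\begin{lemma}\label{lem:nec}
An ideal evolution starting from an exact field conserves helicity.
\end{lemma}
\begin{proof}
With $\omega=i_B\mu$, equation \eqref{eq:ind} reads $\partial_t\omega+d\,i_u\omega=0$. Hence $\omega(t)=dA(t)$ with $A(t)=A(0)-\int_0^ti_u\omega\,ds$. Stokes' formula holds for continuous forms with continuous differential, so
\[
\Hel(B(t+h))-\Hel(B(t))=\int_M\big(A(t+h)-A(t)\big)\wedge\big(\omega(t+h)+\omega(t)\big).
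\]
Dividing by $h$, we see that the time derivative is $-2\int_Mi_u\omega\wedge\omega$. It vanishes because $\omega\wedge\omega=0$.
\end{proof}

\subsection{Volume-preserving diffeomorphisms}
All diffeomorphisms and isotopies in this subsection are smooth and compactly supported.
\begin{itemize}
\item (Moser \cite{Mos}.) On a connected manifold, two volume forms that agree outside a compact set, and whose difference has zero integral, are related by a diffeomorphism isotopic to the identity. A volume-preserving diffeomorphism that is isotopic to the identity is so through volume-preserving diffeomorphisms.
\item (Smale \cite{Sma}, Cerf \cite{Cer}.) Every diffeomorphism of $\R^2$ or $\R^3$ is isotopic to the identity.
\item (Banyaga \cite{Ban}.) Let $G$ be the group of area-preserving diffeomorphisms of an open rectangle. Each $g\in G$ is generated by a compactly supported Hamiltonian $H_t$, and $\Cal(g)=\iint H_t\,d\xi\,dt$ defines a homomorphism. Every element of its kernel is a finite product of commutators.
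\item (Hofer \cite{Hof}.) For each disc $\Delta\subset\R^2$ there is $c>0$ such that $\int\sup|H_t|\,dt\ge c$ whenever the map generated by a compactly supported Hamiltonian $H_t$ sends $\Delta$ to a set disjoint from $\Delta$.
\end{itemize}

\subsection{The $h$-principle for nowhere vanishing fields}
Two nowhere vanishing fields on $\Omega$ are called \emph{homotopic} if they are joined by nowhere vanishing fields, not necessarily divergence-free, which all agree outside a compact set. The open relation $B+\curl a\neq0$ on one-forms $a$ is ample, since in each principal direction its complement is empty or an affine subspace of codimension two. Gromov's convex integration theorem, in its relative and parametric form, therefore gives the following (\cite[\S2.4.3]{Gro}, \cite[Chapters 18 and 20]{EM}).

\begin{theorem}\label{thm:gromov}
Let $B$ be a smooth divergence-free field on a three-manifold $\Omega$.
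\begin{enumerate}
\item If $V$ is nowhere vanishing and equals $B$ outside a compact set, there is a compactly supported $a$ such that $B+\curl a$ is nowhere vanishing and homotopic to $V$.
\item Suppose $a$ is compactly supported and $B$, $B+\curl a$ are nowhere vanishing and homotopic. Then there is a smooth path $a_t$ from $0$ to $a$, supported in a fixed compact set, such that $B+\curl a_t$ never vanishes.
\end{enumerate}
\end{theorem}

\section{Vector fields with a common first integral}\label{S:tube}
In this section $D$ is the open unit disc and $(w,z)$ are coordinates on $D\times\T$. Planar fields are regarded as fields on $D\times\T$ that do not depend on $z$, so $z$ is a first integral for all of them. We identify objects on $D\times\T$ with their periodic lifts to $D\times\R$.

\subsection{Folding a thin tube}
\begin{lemma}\label{lem:fold}
There are absolute constants $\sigma_0\in(0,\frac12)$ and $C_0\ge1$ with the following property. For every $\sigma\in(0,\sigma_0]$ there are arbitrarily small $\lambda>0$, each with an integer $N\geq1$ and an endpoint $F$ of a compactly supported volume-preserving isotopy of $D\times\T$, such that $J(w,z)=F(\sigma w,z/N)$ satisfies
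\begin{equation}\label{eq:J}
|DJ|\le C_0\lambda,\qquad |(DJ)^{-1}|\le C_0/\lambda\qquad\text{on }\overline D\times\R .
\end{equation}
\end{lemma}
\begin{proof}
In this proof $C$ and $c_1$ denote absolute constants. For a large integer $m$, take a simple closed path of the lattice $m^{-1}\Z^2$ that sweeps back and forth across a fixed square in $\frac12D$. Round all its corners with one fixed profile, scaled by $1/m$. We obtain a smooth simple closed curve $c(l)$, parametrized by arclength, with left normal $n(l)$. Its length satisfies $m/C\le\ell\le Cm$, its curvature satisfies $|\mathsf k|\le Cm$ and $|\mathsf k'|\le Cm^2$, and it has a tubular neighbourhood of radius $1/(Cm)$. Set
\[
\Xi(\xi,l)=c(l)+\varrho\,n(l),\qquad\text{where $\varrho$ is the small root of }\ \varrho-\tfrac12\mathsf k(l)\varrho^2=\xi .
\]
For $|\xi|\le c_1/m$, this is an embedding with $\det D\Xi=-1$ and $|D\Xi|\le C$.

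Let $\lambda=\sigma/\sqrt{m\ell}$. If $\sigma_0$ is small, then $2\lambda\le c_1/m$ and $4\lambda<1/m$. For $|w|\le2$ and $z\in\T$ define
\[
e(w,z)=\big(\Xi(\lambda w_1,m\ell z),\ z+\lambda w_2\big)\in D\times\T .
\]
Its Jacobian is $\lambda^2m\ell=\sigma^2$. If $e(w,z)=e(w',z')$, then $w_1=w_1'$ and $z-z'\in m^{-1}\Z$. Hence $\lambda(w_2-w_2')\in m^{-1}\Z$, which forces $w_2=w_2'$ and then $z=z'$. So $e$ is an embedding.

The core of $e$ is the graph of $z\mapsto c(m\ell z)$, and the graphs of $r\,c(m\ell z)$, $0\le r\le1$, join it to the axis. The horizontal vector $n(m\ell z)$ is transverse to all these graphs and makes $\pm m$ turns. Let $R_\vartheta$ denote the rotation by $\vartheta$. With the right choice of sign, $\tilde e(w,z)=e(R_{\mp2\pi mz}w,z)$ is therefore isotopic to the embedding $(w,z)\mapsto(\sigma w,z)$.

By isotopy extension, there is a compactly supported $F$, isotopic to the identity, with $F(\sigma w,z)=\tilde e(w,z)$ for $|w|\le2$. It preserves volume on $\{|w|\le2\sigma\}$. By Moser's theorem we may correct $F$ in the connected region $\{\sigma<|w|<1\}$ so that it preserves volume everywhere, and we may take the isotopy to be volume-preserving.

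Finally let $N=\lceil m\ell/\lambda\rceil$. Then $\lambda/2\le m\ell/N\le\lambda$ and $m/N\le1$, so $J(w,z)=\tilde e(w,z/N)$ satisfies $|DJ|\le C\lambda$. Since $\det DJ=\sigma^2/N\ge\lambda^3/2$, Cramer's rule gives the second bound. Letting $m\to\infty$ makes $\lambda$ as small as we wish.
\end{proof}

\subsection{The cascade}
Condition \eqref{eq:exp} means that $(p-1)(q-1)<1$. We can therefore fix $\beta>0$ and $\epsilon\in(0,1)$ such that
\begin{equation}\label{eq:beta}
(1+3\epsilon)q-1<\beta,\qquad \beta(p-1)+\epsilon p<1 .
\end{equation}

\begin{proposition}\label{prop:tube}
Let $\zeta$ be a smooth function on $[-2,2]$ with $|\zeta'|\le\epsilon$, whose flow $\kappa_s$ maps $[-2,2]$ into itself for $s\ge0$. Let $K_0,K_1:\overline D\to[-2,2]$ be smooth and equal near $\partial D$. Suppose there are smooth divergence-free fields $v_0,v_1$, compactly supported in $D$, such that
\begin{equation}\label{eq:selfsim}
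(v_i-w)\cdot\nabla K_i=\zeta(K_i),\qquad i=0,1 .
\end{equation}
Then $\nabla^\perp K_0\sim\nabla^\perp K_1$ in $D\times\T$.
\end{proposition}
\begin{proof}
Choose $\sigma=e^{-s}\le\sigma_0$ so small that $\theta=\sigma^2$ satisfies $C_0^2\le\theta^{-\epsilon}$. Put $\tau=\theta^\beta$ and $\Lambda=\theta^{-1-3\epsilon}\tau^{-2}$. Take $\lambda,N,F,J$ from Lemma \ref{lem:fold} with
\begin{equation}\label{eq:lambda}
\Lambda^2\lambda^{1-\alpha}<1 .
\end{equation}
Below, $C$ may depend on all these choices, but not on the index $k$.

\smallskip\noindent\textbf{Step 1: one generation.}
Let $\Psi^i_r$ be the flow of $v_i-w$ on $\R^2$. By \eqref{eq:selfsim}, $K_i\circ\Psi^i_r=\kappa_r\circ K_i$ on $\overline D$ for $r\ge0$. The maps $e^{-r}\Psi^i_{-r}$ form an area-preserving isotopy, compactly supported in $D$. Let $\phi_i=e^{-s}\Psi^i_{-s}$, so that $\phi_i^{-1}(w)=\Psi^i_s(w/\sigma)$. Then
\begin{equation}\label{eq:step}
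\begin{aligned}
K_i\circ\phi_i^{-1}(\sigma w)&=\kappa_s(K_i(w))&&\text{for }|w|\le1,\\
K_i\circ\phi_i^{-1}(w)&=\kappa_{-\log|w|}\big(K_i(w/|w|)\big)&&\text{for }\sigma\le|w|\le1 .
\end{aligned}
\end{equation}
For the second line, note that $w/\sigma$ moves radially and reaches $\partial D$ at time $s+\log|w|$. Its right-hand side does not depend on $i$.

Let $S^i_r$, $0\le r\le1$, be a compactly supported volume-preserving isotopy of $D\times\T$ from the identity to $F\circ(\phi_i\times\id)$. We take it stationary near $r=0,1$ and call its generator $V^i_r$. Set $b^i_k=\nabla^\perp(\kappa_{ks}\circ K_i)$. An area-preserving map $\phi$ pushes $\nabla^\perp K$ to $\nabla^\perp(K\circ\phi^{-1})$. Hence \eqref{eq:step} gives
\begin{equation}\label{eq:renorm}
\begin{aligned}
(S^i_1)_*b^i_k&=\theta^{-1}J_*b^i_{k+1}&&\text{on }J(D\times\R),\\
(S^0_1)_*b^0_k&=(S^1_1)_*b^1_k&&\text{outside }J(D\times\R).
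\end{aligned}
\end{equation}
Moreover $|\kappa_r'|\le e^{\epsilon r}$ and $|\kappa_r''|\le Cre^{2\epsilon r}$, so
\begin{equation}\label{eq:bk}
\|b^i_k\|_{C^1}\le C\theta^{-2\epsilon k}.
\end{equation}

\smallskip\noindent\textbf{Step 2: iteration.}
The iterate $J^k$ has constant Jacobian $(\theta/N)^k$, and it intertwines the translations by $N^k$ and by $1$ in $z$. Hence it pushes periodic divergence-free fields to periodic divergence-free fields. The sets $W_k=J^k(D\times\R)$ are periodic and decreasing, with volume $\pi\theta^k$ per period.

Let $t_k=-\tau^k$. For $t\in[t_k,t_{k+1}]$ put $r=(t-t_k)/(t_{k+1}-t_k)$ and
\[
u^i(t)=\frac{(J^k)_*V^i_r}{t_{k+1}-t_k}\quad\text{on }W_k,\qquad u^i(t)=0\quad\text{elsewhere}.
\]
This field is smooth for $t<0$. Let $B^i$ be the smooth solution of \eqref{eq:ind} on $[-1,0)$ with velocity $u^i$ and $B^i(-1)=\nabla^\perp K_i$. By induction and \eqref{eq:renorm}, for $t\in[t_k,t_{k+1}]$,
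\begin{equation}\label{eq:B}
B^i(t)=\theta^{-k}(J^k)_*(S^i_r)_*b^i_k\quad\text{on }W_k,
\end{equation}
and $B^i(t)=B^i(t_k)$ outside a compact subset of $W_k$ (modulo the period). The same induction shows that
\begin{equation}\label{eq:agree}
B^0(t_k)=B^1(t_k)\quad\text{outside }W_k .
\end{equation}

\smallskip\noindent\textbf{Step 3: estimates.}
We drop the index $i$. By \eqref{eq:lambda}, $a=C_0\lambda<1$. From $|DJ^k|\le a^k$ and $\|D^2J^{k+1}\|_\infty\le a\|D^2J^k\|_\infty+Ca^{2k}$ we get $|D^2J^k|\le Ca^k$. Together with \eqref{eq:J}, this gives for every field $V$
\[
|(J^k)_*V|\le (C_0\lambda)^k\|V\|_{C^0},\qquad |\nabla (J^k)_*V|\le C\,C_0^{2k}\|V\|_{C^1}\le C\theta^{-\epsilon k}\|V\|_{C^1}.
\]
Using \eqref{eq:bk} and \eqref{eq:B}, we obtain on $[t_k,t_{k+1}]\times W_k$
\begin{gather}
|u|+|\partial_tu|+|B|+|\partial_tB|\le C(\Lambda\lambda)^k,\label{eq:small}\\
|\nabla u|\le C(\theta^{-\epsilon}/\tau)^k\le C\Lambda^k,\qquad|\nabla B|\le C\theta^{-(1+3\epsilon)k}\le C\Lambda^k.\label{eq:grad}
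\end{gather}
Since $\Lambda^2\lambda<1$, the quantity $|\partial_tu|+|u||\nabla u|+|B||\nabla B|$ is bounded.

Write $B-B(-1)$ as the sum of the increments acquired during the intervals $[t_k,t_{k+1}]$, each extended as a constant in time before and after its interval. The $k$-th increment is supported in $W_k$, has size at most $C(\Lambda\lambda)^k$, and has space-time Lipschitz constant at most $C\Lambda^k$. Its $C^\alpha$ norm is therefore at most $C(\Lambda\lambda^{1-\alpha})^k$, which is summable. The same applies to $u$. So $u$ and $B$ extend to $C^\alpha$ fields up to $t=0$, with $u(0)=0$.

For the Sobolev norms, \eqref{eq:grad} gives
\[
\int_{-1}^0\|\nabla u\|_{L^p}^p\,dt\le C\sum_k\tau^k\theta^k(\theta^{-\epsilon}/\tau)^{pk}=C\sum_k\theta^{k(1-\beta(p-1)-\epsilon p)} .
\]
On $W_j\setminus W_{j+1}$ the field $B$ does not change after time $t_{j+1}$, so
\[
\int_{-1}^0\|\nabla B\|_{L^q}^q\,dt\le C\sum_k\tau^k\sum_{j\le k}\theta^{j(1-(1+3\epsilon)q)}\le C\sum_k\theta^{k(\beta+1-(1+3\epsilon)q)} .
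\]
Both series converge by \eqref{eq:beta}. The time derivatives are bounded by \eqref{eq:small}.

\smallskip\noindent\textbf{Step 4: gluing.}
By \eqref{eq:agree} and \eqref{eq:small}, $B^0(0)=B^1(0)$. Take $(u^0(t),B^0(t))$ for $t\le0$ and $(-u^1(-t),B^1(-t))$ for $t\ge0$. This pair is continuous across $t=0$, so neither its derivatives nor the equation acquire a singular part there. After an affine change of time it is the required evolution.
\end{proof}

\subsection{Proof of Proposition \ref{prop:swap}}
We cut the square $(-2,2)^2$ along an arc and reassemble it so that the two slabs are exchanged. We then show that a neighbourhood of the arc satisfies the hypotheses of Proposition \ref{prop:tube}.

\smallskip\noindent\textbf{Step 1: the cut.}
Let $\zeta(x)=\epsilon'x(1-x^2)^3$, with $\epsilon'>0$ so small that $|\zeta'|\le\epsilon$ on $[-2,2]$. On $[\frac34,1)$, the positive solutions of
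\begin{equation}\label{eq:f}
(\zeta f)'=-2f
\end{equation}
are the multiples of $\zeta^{-1}\exp(-\int^x2/\zeta)$. They have negative derivative, and they vanish to infinite order at $x=1$ because $\zeta$ has a triple zero there. So there is a smooth $f:\R\to[0,1]$ which equals $1$ for $x\le\frac12$, is positive for $x<1$, vanishes for $x\ge1$, and solves \eqref{eq:f} for $x\ge\frac34$. Since $\zeta$ is odd, $\tilde f(x)=f(-x)$ solves \eqref{eq:f} for $x\le-\frac34$.

Consider the two triples of functions
\[
\mathcal G_0=\{-\tilde f,\ 0,\ f\},\qquad \mathcal G_1=\{-\tilde f,\ f-\tilde f,\ f\},
\]
and let $\Gamma_i$ be the union of the graphs over $[-1,1]$ of the functions in $\mathcal G_i$. In each triple, two consecutive graphs meet at $x=1$ and the other two consecutive graphs meet at $x=-1$. Thus $\Gamma_i$ is a zigzag arc with two cusps. Define
\[
E(x,y)=\begin{cases}(x,y+f(x))&\text{if }-\tilde f(x)<y<0,\\ (x,y-\tilde f(x))&\text{if }0<y<f(x),\\ (x,y)&\text{otherwise.}\end{cases}
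\]
Since $f=0$ for $x\ge1$ and $\tilde f=0$ for $x\le-1$, this is a smooth diffeomorphism from $\R^2\setminus\Gamma_0$ onto $\R^2\setminus\Gamma_1$. It preserves area, $x$ and $\partial_y$, and it is the identity outside $[-1,1]^2$. For $|x|\le\frac12$ it exchanges the two slabs. Therefore
\begin{equation}\label{eq:EB}
(E\times\id)_*B=B'\quad\text{outside }\Gamma_1\times\T .
\end{equation}
Also, $B=\partial_y$ near $\Gamma_0\times\T$ and $B'=\partial_y$ near $\Gamma_1\times\T$.

\smallskip\noindent\textbf{Step 2: contracting fields.}
For a function $\gamma(x)$, let
\[
Z_\gamma=\zeta\,\partial_x+\big(-(2+\zeta')y+2\gamma+(\zeta\gamma)'\big)\partial_y .
\]
Then $\dive Z_\gamma=-2$, and $Z_\gamma$ differentiates $y-\gamma$ to $-(2+\zeta')(y-\gamma)$. The shear $(x,y)\mapsto(x,y+\gamma_1(x))$ pushes $Z_\gamma$ to $Z_{\gamma+\gamma_1}$. By \eqref{eq:f}, $Z_{\gamma+f}=Z_\gamma$ for $x\ge\frac34$ and $Z_{\gamma+\tilde f}=Z_\gamma$ for $x\le-\frac34$.

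Put $P_\gamma^\delta=\{|x|\le1+\delta,\ |y-\gamma(x)|\le\delta\}$. For small $\delta$, the three sets $P^{2\delta}_\gamma$, $\gamma\in\mathcal G_i$, overlap only near the cusps, where the corresponding fields $Z_\gamma$ coincide. These fields therefore define one smooth field $Z^i$ on the union. On each vertical line, $E$ translates the intervals cut out by $\mathcal G_0$ onto those cut out by $\mathcal G_1$. So $E$ maps the first union minus $\Gamma_0$ onto the second union minus $\Gamma_1$, and by the shear property $E_*Z^0=Z^1$.

The field $Z_\gamma$ points strictly inward along the four sides of $P^\delta_\gamma$. The union of the $P^\delta_\gamma$, $\gamma\in\mathcal G_0$, is a closed disc with piecewise smooth boundary, because $f'<0$ on $[\frac34,1)$. In coordinates that straighten $Z^0$ near a corner, the boundary is a Lipschitz graph, which we mollify. We obtain a smooth closed disc $\Sigma_0$, containing $\Gamma_0$ in its interior, with $Z^0$ strictly inward on $\partial\Sigma_0$. Let $\Sigma_1=\Gamma_1\cup E(\Sigma_0\setminus\Gamma_0)$. It is the smooth disc bounded by $E(\partial\Sigma_0)$, and it has the same area. We take $\delta$ so small that $B=\partial_y$ on $\Sigma_0\times\T$ and $B'=\partial_y$ on $\Sigma_1\times\T$.

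\smallskip\noindent\textbf{Step 3: round coordinates.}
The form $\varpi=-\frac12i_{Z^0}(dx\wedge dy)$ satisfies $d\varpi=dx\wedge dy$ and is positive on $\partial\Sigma_0$. Parametrize $\partial\Sigma_0$ by $\vartheta\mapsto\mathsf c(\vartheta)$ so that $\mathsf c^*\varpi=\frac c2d\vartheta$, where $c=|\Sigma_0|/\pi$. For small $r\geq0$, let $\iota_0(e^{-r}(\cos\vartheta,\sin\vartheta))$ be the image of $\mathsf c(\vartheta)$ under the flow of $Z^0$ at time $r$. Then $\iota_0^*\varpi=\frac c2e^{-2r}d\vartheta$. So near $\partial D$ the map $\iota_0$ has Jacobian $c$ and pulls $Z^0$ back to $-w$. The same holds for $\iota_1=E\circ\iota_0$ and $Z^1$.

Extend these germs to diffeomorphisms $\iota_i:\overline D\to\Sigma_i$. By Moser's theorem we may assume that both have Jacobian $c$ everywhere. Then $v_i=\iota_i^*Z^i+w$ is divergence-free and compactly supported in $D$. The functions $K_i=x\circ\iota_i$ agree near $\partial D$ and satisfy \eqref{eq:selfsim}.

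Let $\chi=E$ outside $\Sigma_0$ and $\chi=\iota_1\circ\iota_0^{-1}$ on $\Sigma_0$. This is a compactly supported area-preserving diffeomorphism of $(-2,2)^2$. By the theorems of Smale and Moser, $B'\sim B''$, where $B''=(\chi\times\id)^*B'$. By \eqref{eq:EB}, $B''=B$ outside $\Sigma_0\times\T$. In the chart $\iota_0\times\id$ we have $B=c^{-1}\nabla^\perp K_0$ and $B''=c^{-1}\nabla^\perp K_1$. Proposition \ref{prop:tube} gives $B\sim B''$. \qed

\section{Nowhere vanishing vector fields}\label{S:nv}

\subsection{Plugs}
A \emph{box} for $B$ is an open set with coordinates $(x,y,z)\in(-2,2)^2\times\T$ in which $\mu$ is a constant multiple of $dx\,dy\,dz$ and $B$ is a positive constant multiple of $\partial_y$. We normalize both constants to $1$. Write $\xi=(x,z)$ and $U=\{|x|<\frac12,\ |z|<\frac14\}$. The \emph{core} of the box is $Q=\{\xi\in U,\ |y|<1\}$.

Every point where $B\ne0$ lies in the core of an arbitrarily small box. Indeed, in a flow box we can take $2\pi z$ to be the angle around a nearby line of $B$, $x$ an affine function of the squared distance from that line, and $y$ an affine function of time. Like flow boxes, these boxes can be chosen to depend continuously on $B$ in the smooth topology.

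A \emph{plug} is a smooth divergence-free field, equal to $\partial_y$ outside a compact subset of $Q$, all of whose lines in $Q$ run from the bottom to the top. The line that enters at $\xi$ exits at $g(\xi)$ after a time $2+h(\xi)$. We call $(g,h)$ the \emph{data} of the plug. Here $g$ belongs to the group $G$ of $U$, while $h\in C^\infty_c(U)$ and $\int h=0$. We need three facts.

\smallskip
(P1) \emph{Plugs with the same data are equivalent.} Match the points reached at equal times from equal entry points. This defines a compactly supported volume-preserving diffeomorphism of $Q$ that conjugates the two plugs. The theorems of Cerf and Moser apply to it.

\smallskip
(P2) \emph{Placing a plug with data $(g',h')$ above one with data $(g,h)$ gives the data $(g'\circ g,\ h+h'\circ g)$.}

\smallskip
(P3) \emph{The data $(g,0)$ can be realized in any slab $U\times I\subset Q$. If $\int h=0$, the data $(\id,h)$ can be realized in any slab with $|I|>\sup|h|$.} For $(g,0)$ we use a twist. For $(\id,h)$, choose $\rho\in C_c^\infty(I)$ with $\int\rho=1$ and $|h\rho|<1$. The field $(1+h\rho)^{-1}\partial_y$ preserves the volume form $(1+h\rho)\mu$ and has the right transit times. We push it forward by a Moser diffeomorphism, supported in the slab, which takes this volume form to $\mu$.

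\smallskip
The second construction in (P3) changes $i_B\mu$ by an isotopy, so it does not change the helicity. By (P1)--(P3) and \eqref{eq:twist}, a plug with $\sup|h|<\frac12$ has zero helicity relative to $\partial_y$ if and only if $\Cal(g)=0$.

\begin{lemma}\label{lem:cob}
Every $h\in C_c^\infty(U)$ with $\int h=0$ is a finite sum $\sum_j(\eta_j\circ\varphi_j-\eta_j)$, with $\varphi_j\in G$, $\eta_j\in C_c^\infty(U)$ and $\int\eta_j=0$.
\end{lemma}
\begin{proof}
Write $h=\dive V$ with $V$ compactly supported in $U$. Near each point, the infinitesimal rotations about two suitable nearby centres span the plane. By a partition of unity, $V=\sum_jf_j\,\partial_{\vartheta_j}$, where $\vartheta_j$ is the angle about the centre of a closed disc $\Delta_j\subset U$ and $f_j$ is supported in a concentric annulus inside $\Delta_j$. Thus $h=\sum_j\partial_{\vartheta_j}f_j$, and the $j$-th term has zero mean on each circle of the $j$-th annulus.

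Let $\varphi_j\in G$ be the rotation by the angle $2\pi\sqrt2$ on $\Delta_j$. Since $\sqrt2$ is Diophantine, Fourier series in $\vartheta_j$ give a smooth solution of $\eta_j\circ\varphi_j-\eta_j=\partial_{\vartheta_j}f_j$, supported in the annulus and with zero mean on each circle.
\end{proof}

\begin{lemma}\label{lem:plug}
Let $b$ be a plug with data $(g,h)$. If $\Hel(b,\partial_y)=0$ and $\sup|h|<\frac12$, then $b\sim\partial_y$ in the box.
\end{lemma}
\begin{proof}
Call data \emph{reachable} if the plugs having them are equivalent to $\partial_y$. Suppose $(g',h')$ is reachable and $\sup|h'|<\frac12$. Realize these data in the upper half of $Q$, and divide the lower half into four slabs of thickness $\frac14$. By (P1) we may fill these slabs with any four plugs whose total data are trivial. By Proposition \ref{prop:swap}, after an affine change of $y$, we may then exchange the second and the third.

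First use, from bottom to top, $(\varphi,0),(\varphi^{-1},0),(\psi,0),(\psi^{-1},0)$. If $h'=0$, we find that $(g'\psi^{-1}\varphi^{-1}\psi\varphi,0)$ is reachable. Since $\Cal(g)=0$, Banyaga's theorem shows that $(g,0)$ is reachable.

Next use $(\varphi,0),(\varphi^{-1},0),(\id,\eta),(\id,-\eta)$, with $\int\eta=0$ and $\sup|\eta|<\frac14$. We find that $(g',\,h'+\eta\circ\varphi-\eta)$ is reachable. Decompose $h$ by Lemma \ref{lem:cob}. Starting from $(g,0)$, add the terms $\frac1n(\eta_j\circ\varphi_j-\eta_j)$ in cyclic order, $n$ times each. For large $n$, every partial sum is uniformly close to a function $th$ with $t\in[0,1]$, so all the steps are allowed. Hence $(g,h)$ is reachable.
\end{proof}

\subsection{Homotopic fields}
\begin{proposition}\label{prop:hom}
Let $\Omega$ be a connected open subset of $M$ or of $\R^3$. Let $B$ be smooth and exact, and let $B'=B+\curl a$ with $a$ smooth and compactly supported in $\Omega$. If $B$ and $B'$ are nowhere vanishing and homotopic in $\Omega$, and $\Hel(B',B)=0$, then $B\sim B'$ in $\Omega$.
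\end{proposition}
\begin{proof}
Theorem \ref{thm:gromov} gives a path $B_t=B+\curl a_t$ without zeros in $\Omega$. Take a smooth family of small flow boxes for $B_t$ around a fixed point, and insert a twist that depends smoothly on $t$. By \eqref{eq:twist} we can arrange that $\Hel(B_t,B)=0$ for all $t$, without changing the endpoints. It now suffices to prove that $B_t\sim B_{t_0}$ for $t$ close to any given $t_0$.

Cover the supports of the $a_t$ by open sets $O_1,\dots,O_n$, each compactly contained in the core of a box for $B_{t_0}$ inside $\Omega$. Since $\Omega$ is connected, we may assume $O_j\cap O_{j+1}\ne\emptyset$, allowing repetitions. Use a fixed partition of unity to write $a_t-a_{t_0}=\sum_ja^j$, with $a^j$ supported in $O_j$. Choose one-forms $c^j$ supported in $O_j\cap O_{j+1}$ with $\int c^j\wedge i_{B_{t_0}}\mu\ne0$. Set $B^0=B_{t_0}$, $B^n=B_t$, and
\[
B^j=B_{t_0}+\curl(a^1+\dots+a^j+e_jc^j),\qquad 0<j<n .
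\]
By \eqref{eq:rel} and the implicit function theorem, we can choose the numbers $e_j$ so that $\Hel(B^j,B_{t_0})=0$ and $e_j\to0$ as $t\to t_0$.

Then $B^j-B^{j-1}$ is the curl of a form supported in $O_j$, and all the $B^j$ tend to $B_{t_0}$ smoothly as $t\to t_0$. For $t$ close to $t_0$, the field $B^{j-1}$ therefore has a box whose core contains $O_j$, and in this box $B^j$ is a plug with $\sup|h|<\frac12$. Lemma \ref{lem:plug} gives $B^{j-1}\sim B^j$ for every $j$.
\end{proof}

\section{Vector fields with zeros}\label{S:zeros}
We now remove the homotopy assumption. Let $\BB$ be the open unit ball of $\R^3$.

\begin{proposition}\label{prop:ball}
Let $B,B'$ be smooth divergence-free fields on $\overline\BB$ with only linear zeros. Assume that they agree and do not vanish near $\partial\BB$, and that $\Hel(B',B)=0$. Then $B\sim B'$ in $\BB$.
\end{proposition}
\begin{proof}
\textbf{Step 1: shrinking by one half.}
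Write $R_rB(x)=rB(x/r)$. For $\frac12\le r\le1$ define the continuous field
\[
V_r=R_rB\quad\text{on }r\BB,\qquad V_r(x)=|x|\,B(x/|x|)\quad\text{for }r\le|x|\le1 .
\]
Then $V_1=B$, all the $V_r$ agree on $\partial\BB$, and $V_r$ has no zeros outside $r\BB$. We use freely that such fields and homotopies can be smoothed and adjusted near the boundary.

By cutting off vector potentials, we find a divergence-free field on the shell $\{\frac12\le|x|\le1\}$ that equals $B$ near the outer sphere and $R_{1/2}B$ near the inner one. By Theorem \ref{thm:gromov}, there is such a field $B_{\rm sh}$ which is nowhere vanishing and homotopic to $V_{1/2}$ relative to the two spheres. For any field $W$ on $\overline\BB$ that equals $B$ near $\partial\BB$, define
\[
\mathcal RW=B_{\rm sh}\quad\text{on the shell},\qquad\mathcal RW=R_{1/2}W\quad\text{on }\tfrac12\BB .
\]
After inserting a twist in $B_{\rm sh}$, we may assume $\Hel(\mathcal RB,B)=0$. By scaling, $\Hel(\mathcal RB',\mathcal RB)=2^{-6}\Hel(B',B)=0$. Hence also $\Hel(\mathcal RB',B')=0$.

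We claim that $B\sim\mathcal RB$ in $\BB$. Near each of the finitely many zeros $x_j$ of $B$ we have $B=(\phi_j)_*L_j$, where $L_j$ is a linear field and $\phi_j$ is a volume-preserving germ with $\phi_j(0)=x_j$. Linear fields are invariant under $R_r$. So near $rx_j$ we have $R_rB=(\phi_{j,r})_*L_j$, where $\phi_{j,r}(x)=r\phi_j(x/r)$ is again volume-preserving.

The local isotopies $\phi_{j,r}\circ\phi_j^{-1}$ are generated by divergence-free fields on small disjoint balls. Cutting off their potentials, we extend them to a compactly supported volume-preserving isotopy $\psi_r$ of $\BB$ with $\psi_1=\id$. Each field $\psi_r^*V_r$ equals $B$ near the points $x_j$ and has no other zeros. Therefore $B$ and $\tilde B=\psi_{1/2}^*\mathcal RB$ are homotopic in $\Omega=\BB\setminus\{x_j\}_j$.

We can write $\tilde B-B=\curl a$ with $a$ compactly supported in $\BB$. The form $a$ is closed near each $x_j$, so after subtracting an exact form it is compactly supported in $\Omega$. Since $\Hel(\tilde B,B)=0$, Proposition \ref{prop:hom} gives $B\sim\tilde B\sim\mathcal RB$. The shell part of $V_r$ is the same for $B'$, so the same argument gives $B'\sim\mathcal RB'$.

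\smallskip\noindent\textbf{Step 2: shrinking to a point.}
Let $(\bar u,\bar B)$ be an ideal evolution in $\BB$ from $B$ to $\mathcal RB$. Let $\tau_k=(k+1)^{-2}$, $t_k=\sum_{j<k}\tau_j$ and $t_*=\lim t_k$. On $[t_k,t_{k+1}]\times2^{-k}\BB$ set
\[
u(t,x)=\frac{2^{-k}}{\tau_k}\,\bar u\Big(\frac{t-t_k}{\tau_k},2^kx\Big),\qquad B(t,x)=2^{-k}\bar B\Big(\frac{t-t_k}{\tau_k},2^kx\Big).
\]
Outside $2^{-k}\BB$ set $u=0$ and $B(t)=\mathcal R^kB$. This solves \eqref{eq:ind} and leads from $\mathcal R^kB$ to $\mathcal R^{k+1}B$.

By scaling, the $k$-th piece of $u$ and the $k$-th increment of $B$ have $C^\alpha$ norms at most $C\tau_k^{-2}2^{-(1-\alpha)k}$. Their $W^{1,p}$ and $W^{1,q}$ norms are at most $C\tau_k^{-2}2^{-3k/p}$ and $C\tau_k^{-1}2^{-3k/q}$, respectively. All three sequences are summable. On $[t_k,t_{k+1}]\times2^{-k}\BB$ we also have
\[
|\partial_tu|+|u||\nabla u|+|B||\nabla B|\le C\tau_k^{-2}2^{-k}.
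\]
So the solution extends up to $t_*$ with the regularity of Definition \ref{def:ev}, and $u(t_*)=0$.

We do the same for $B'$. The fields $\mathcal R^kB$ and $\mathcal R^kB'$ agree outside $2^{-k}\BB$, so the two solutions have the same value at $t_*$. We glue the first to the time reversal of the second, as in Proposition \ref{prop:tube}. The set of singular times is still countable and closed.
\end{proof}

\begin{lemma}\label{lem:gen}
Let $B$ be a smooth divergence-free field on $M$ whose zeros outside a compact subset of an open set $O$ are linear. Then $B+\curl c$ has only linear zeros, for some $c$ compactly supported in $O$.
\end{lemma}
\begin{proof}
Linear zeros are isolated. So there is an open set $O'\Subset O$ that contains the compact set and has no zeros on its boundary. Choose finitely many forms $c_i$, compactly supported in $O'$, whose curls span the tangent space at every zero of $B$ in $O'$. By Sard's theorem, for almost every small vector $(e_i)$ the zeros of $B+\sum_ie_i\curl c_i$ in $O'$ are nondegenerate, and hence finite in number.

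In a volume-preserving chart centred at such a zero, the field is $Lx+\curl a$, with $L$ invertible and $a$ vanishing to third order at $0$. Multiply $a$ by a cutoff that vanishes for $|x|\le\delta$ and equals $1$ for $|x|\ge2\delta$. The new field is $Lx+O(|x|^2)$, uniformly in $\delta$. For small $\delta$ it has no new zeros, and it is linear near $0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Necessity is Lemma \ref{lem:nec}. Assume $\Hel(B_0)=\Hel(B_1)$. Cover $M$ by open sets $\Omega_1,\dots,\Omega_n$, each a round ball in a volume-preserving chart, with $\Omega_j\cap\Omega_{j+1}\ne\emptyset$. Put $O_j=\Omega_{j+1}\cup\dots\cup\Omega_n$. We construct fields $B^j=B_1-\curl a^j$, starting from $B^0=B_0$, such that:
\begin{itemize}
\item $a^j$ is compactly supported in $O_j$, so that $B^n=B_1$;
\item $B^j$ has only linear zeros and $\Hel(B^j)=\Hel(B_1)$;
\item $B^j=B^{j-1}$ outside a compact subset of $\Omega_j$.
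\end{itemize}

Given $B^{j-1}$ with $j<n$, split $a^{j-1}=a'+a''$, with $a'$ compactly supported in $\Omega_j$ and $a''$ compactly supported in $O_j$. The field
\[
B^{j-1}+\curl a'=B_1-\curl a''
\]
has only linear zeros outside $\supp a'\cap\supp a''$, which is a compact subset of the nonempty open set $\Omega_j\cap O_j$. Inside this open set, we first make all the zeros linear by Lemma \ref{lem:gen}, and then restore the helicity by a twist. The result is $B^j$. For $j=n$ we take $B^n=B_1$, which is allowed because $O_{n-1}=\Omega_n$.

Each $B^j$ has finitely many zeros. After shrinking the ball $\Omega_j$ slightly, we may therefore assume that there are none on its boundary. Proposition \ref{prop:ball} gives $B^{j-1}\sim B^j$, and so $B_0\sim B_1$.
\end{proof}

\section{Some remarks on rigidity}\label{S:rem}
By Proposition \ref{prop:hom}, every twist of $\partial_y$ with zero Calabi invariant can be undone by an ideal evolution in $Q$. We now show that, if its holonomy is not the identity, this cannot be done while the field stays braided.

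\begin{proof}[Proof of Proposition \ref{prop:rigid}]
Let $\omega=i_B\mu$ and $e=-i_u\omega$. Then $\partial_t\omega=de$ and $e(B)=0$. Mollify in space and time at a small scale $\delta$. We have $\partial_t\omega^\delta=de^\delta$ and $B^\delta\cdot\partial_y\ge c>0$, with $c$ independent of $\delta$. Since $e$ is bounded, $e(B)=0$, and $B$ is uniformly continuous,
\begin{equation}\label{eq:EdotB}
\sup|e^\delta(B^\delta)|\to0\qquad\text{as }\delta\to0 .
\end{equation}

Let $\Phi_t(\xi,y)$ be the point at height $y$ on the line of $B^\delta(t)$ that enters at $\xi$. Then $\Phi_t^*\omega^\delta(t)$ is the area form $\nu$ of $U$, for every $t$. Put $v=\partial_t\Phi_t\circ\Phi_t^{-1}$. Differentiating in $t$, we see that $\Phi_t^*(e^\delta+i_v\omega^\delta)$ is closed. It vanishes near the bottom and the sides of $Q$, so it equals $dH_t$ with $H_t=0$ there. Evaluating on $\partial_y$ gives
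\[
\partial_yH_t=\frac{e^\delta(B^\delta)}{B^\delta\cdot\partial_y}\circ\Phi_t .
\]
By \eqref{eq:EdotB}, $H_t\to0$ uniformly as $\delta\to0$.

At the top, $e^\delta=0$ and $\Phi_t$ is the holonomy $g^\delta_t$ of $B^\delta(t)$. There the identity becomes $(g_t^\delta)^*(i_v\nu)=dH_t(\cdot,1)$. Thus the isotopy $g^\delta_t$, $-1\le t\le2$, is generated by a compactly supported Hamiltonian that tends to zero uniformly.

As $\delta\to0$, the maps $g_2^\delta\circ(g^\delta_{-1})^{-1}$ converge uniformly to $g_1\circ g_0^{-1}$, where $g_i$ is the holonomy of $B_i$. If $g_0\ne g_1$, they move some fixed disc off itself for all small $\delta$. This contradicts Hofer's theorem.
\end{proof}

\begin{remark}\label{rem:sharp}
The restrictions on the exponents cannot be dropped. On $M=\T^3$, let $B_0=(\sin2\pi z,\cos2\pi z,0)$ and $B_1=c\,(\sin\phi(z),\cos\phi(z),0)$. Here $\phi$ is smooth, uniformly close to $2\pi z$, zero on an interval, and satisfies $\phi(z+\frac12)=\phi(z)+\pi$. Both fields are exact and nowhere vanishing, and for a suitable $c>0$ they have the same helicity. The closed lines of $B_0$ fill a null set, while $B_1$ has an open set of closed lines with a common period.

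Suppose they were joined by an evolution with $u,B\in W^{1,2}\cap L^\infty$. By \cite[Theorem 1.1]{BT}, the flows of $\partial_t+u$ and $B$ would commute. The flows of $B_0$ and $B_1$ would then be conjugate by an invertible measure-preserving map, which is impossible. So for $p=q$, Theorem \ref{thm:main} holds on $\T^3$ exactly when $p<2$. The example also excludes Lipschitz evolutions.
\end{remark}

\begin{remark}
Some hypothesis on the zeros is needed. Along almost every trajectory of $u$, the field $B$ solves a linear equation with integrable coefficients. By Gronwall's lemma, the volume of $\{B=0\}$ is therefore conserved by ideal evolutions. We do not know whether this volume and the helicity are the only invariants among all smooth exact fields.
\end{remark}

\end{document}
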